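# The mixing time of the open ASEP in every phase

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the mixing time of the open asymmetric simple exclusion process on $N$ sites, for every asymmetry $q\in[0,1)$ and all boundary rates $\alpha,\beta>0$, $\gamma,\delta\ge0$. It has order $N^{3/2}$ in the maximal current phase and order $N^2$ on the coexistence line, in both cases without cutoff. In the high and low density phases there is cutoff at an explicit multiple of $N$. This proves conjectures of Gantert, Nestoridi and Schmid and of Elboim and Schmid. We also prove that the shock on the coexistence line converges to a reflected Brownian motion.

## 1. Results

In the open ASEP on $\{1,\dots,N\}$, particles jump right at rate $1$ and left at rate $q\in[0,1)$, subject to exclusion. They enter and leave at site $1$ at rates $\alpha$ and $\gamma$. They leave and enter at site $N$ at rates $\beta$ and $\delta$. We fix $\alpha,\beta>0$ and $\gamma,\delta\ge0$. Let
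$$a=\frac{1-q-\alpha+\gamma+\sqrt{(1-q-\alpha+\gamma)^2+4\alpha\gamma}}{2\alpha},$$
and define $b$ in the same way from $(\beta,\delta)$. Let $d_N(t)$ be the total variation distance to stationarity at time $t$, maximized over initial states. Put $t_{\rm mix}(\varepsilon)=\inf\{t:d_N(t)\le\varepsilon\}$.

**Theorem 1.** Let $\varepsilon\in(0,1)$.

1. *(Maximal current phase.)* If $\max(a,b)\le1$, then $t_{\rm mix}(\varepsilon)\asymp N^{3/2}$.
2. *(Coexistence line.)* If $a=b>1$, then $t_{\rm mix}(\varepsilon)\asymp N^{2}$.
3. *(Low and high density phases.)* If $a>\hat b:=\max(b,1)$, then
$$\lim_{N\to\infty}\frac{t_{\rm mix}(\varepsilon)}N=\frac{(a^2-1)(\hat b+1)^2}{(1-q)(a-\hat b)(a\hat b-1)}.$$
The same holds with $a$ and $b$ exchanged.

In cases 1 and 2 there is no cutoff. In fact, $\lim_{\varepsilon\uparrow1}\limsup_N t_{\rm mix}(\varepsilon)/t_{\rm mix}(1/2)=0$.

Following Schmid and Yang [SY], define the shock location $\mathsf M_t$ as the first minimizer of $j\mapsto\sum_{i\le j}(2\eta_t(i)-1)$ on $\{0,\dots,N\}$.

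**Theorem 2.** Let $a=b>1$, $\rho_-=1/(1+a)$ and $\rho_+=a/(1+a)$. Start from the product measure with density $\rho_-$ on sites $i\le x_N$ and $\rho_+$ elsewhere, where $x_N/N\to x\in[0,1]$.

Then $(\mathsf M_{N^2t}/N)_{t\ge0}$ converges in law, locally uniformly, to reflected Brownian motion on $[0,1]$ started at $x$, with generator
$$D\,\partial_x^2,\qquad D=\frac{1-q}{a-a^{-1}}.$$
Moreover, for each $T$, with probability tending to one,
$$\sum_{i\le j}\eta_t(i)=\rho_-\min(j,\mathsf M_t)+\rho_+(j-\mathsf M_t)_++O(N^{2/3})$$
uniformly in $j\le N$ and $t\le TN^2$.

### Previous results

Gantert, Nestoridi and Schmid [GNS] proved that the mixing time has order $N$ in case 3. Cases 3, 1 and 2 settle their Conjecture 1.8, Conjecture 1.9 and Question 1.10, respectively.

For the open TASEP ($q=\gamma=\delta=0$), the three cases were settled by Schmid [S], Schmid and Sly [SS], and Elboim and Schmid [ES]. Those proofs use last passage percolation, which is unavailable for $q>0$. The extension to the ASEP is the three-part conjecture of [ES].

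For $q>0$, Ferrari and Schmid [FS] obtained the order $N^{3/2}$ when $a,b=1+O(N^{-1/2})$ and the rates approximately satisfy Liggett's condition. To our knowledge, the order was open in the rest of the maximal current phase and on the coexistence line.

Schmid and Yang [SY] give a sharp description of the *stationary* shock under Liggett's condition. Theorem 2 describes its motion and needs no such condition. It confirms the domain wall theory of [KSKS] on the diffusive scale. The resulting rate $D\pi^2/N^2$ matches the Bethe ansatz prediction of [dGE] for the spectral gap, although we do not prove that prediction. Exact random walk descriptions of the shock are known on special parameter manifolds; see [Sch].

### Method

TASEP evolution commutes with taking the minimum of height functions. Lemma 3 is a substitute for the ASEP that allows boundaries and gives exact equalities away from the crossing point.

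In the maximal current phase, we first show that the full and empty processes agree in a small macroscopic window. We then show that, with positive probability, a bottleneck forms in this window and determines the entire later configuration.

## 2. Preliminaries

Put
$$v=\frac{1-q}2,\qquad A=\frac{a-1}{a+1},\qquad B=\frac{b-1}{b+1}.$$
Spatial intervals are integer intervals. Constants $c,C>0$ may depend on the rates and change from line to line.

### Height functions

A height function $h$ is a real function with increments $\pm1$. It encodes a configuration through $h(x)-h(x-1)=1-2\eta^h(x)$.

Each $x\in\mathbb Z$ carries a Poisson up-clock of rate $1$ and a down-clock of rate $q$. The *bulk rules* are
$$\text{up: }h(x)\leftarrow\min\{h(x-1),h(x+1)\}+1,\qquad \text{down: }h(x)\leftarrow\max\{h(x-1),h(x+1)\}-1.$$
An endpoint $e$ of the domain, with inner neighbour $e'$, is of one of two kinds.

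* A *reservoir* has its own up- and down-clocks, which set $h(e)\leftarrow h(e')\pm1$. Their rates are $(\alpha,\gamma)$ on the left and $(\beta,\delta)$ on the right.
* At a *wall*, the relation $h(e)=h(e')+1$ is restored after every update. The adjacent site is always occupied at a left wall and always empty at a right wall.

A trajectory is called a *solution*. All solutions share the clocks. Unless stated otherwise, solutions live on $[0,N]$ with the given reservoirs, and so encode the open ASEP. The reflection $x\mapsto N-x$ exchanges the two reservoirs.

For $a>0$ we have
$$\alpha=\gamma/a+(1-q)/(1+a).\tag{1}$$
Hence, by changing only the up-rates $\alpha,\beta$, we can realize any parameters $A',B'\in(-1,1)$. We call this *system $(A',B')$*. A smaller parameter means a faster up-clock, and we couple these clocks by thinning.

Say that $h'$ is *at least as fast* as $h$ at $e$ if $h'$ has a wall there, or if both have reservoirs there and the up-rate of $h'$ is at least that of $h$. Let $h,h'$ obey the bulk rules inside an interval $I$. The following facts are checked one update at a time.

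* **(M1)** The order $h\le h'$ on $I$ is preserved if, at each endpoint, either it holds at all times or $h'$ is at least as fast as $h$.
* **(M2)** The order $\eta^h\le\eta^{h'}$, which says that $h-h'$ is nondecreasing, is preserved if $h'$ is at least as fast on the left and $h$ is at least as fast on the right. In that case, at a common left reservoir $h-h'$ is nondecreasing in time. At a common right reservoir it is nonincreasing in time.

Let $L_{s,t}(y,\cdot)$ be the solution started at time $s$ from the wedge $|\cdot-y|$, and write $L_t=L_{0,t}$. By (M1), every solution satisfies
$$h_t(x)\le h_s(y)+L_{s,t}(y,x).\tag{2}$$
Write $L^{\mathbb Z}$ for wedge solutions on $\mathbb Z$, and $L^{[r]}(y,\cdot)$ for the wedge solution on $[y-r,y+r]$ with two walls. The latter uses only clocks strictly inside this box. It dominates $L(y,\cdot)$ if the box lies in $[0,N]$.

The full and vacant initial states give $F_t=L_t(N,\cdot)$ and $V_t=L_t(0,\cdot)$. Let $\tau$ be the first time that $F-V$ is constant. By (M2),
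$$d_N(t)\le\mathbb P(\tau>t),\qquad \mathbb P(\tau>t+s)\le\mathbb P(\tau>t)\,\mathbb P(\tau>s).$$
Therefore cases 1 and 2 of Theorem 1, including the absence of cutoff, follow from these two statements with $z=3/2$ and $z=2$:
$$\lim_{s\downarrow0}\liminf_N d_N(sN^z)=1,\tag{3}$$
$$\liminf_N\mathbb P(\tau\le sN^z)>0\quad\text{for every }s>0.\tag{4}$$

### Published inputs

**(I1) Tails on $\mathbb Z$** [ACG, Section 3 and Appendix B]. For each $\kappa<1$ there are $c,C$ such that, for $t\ge1$, $|x|\le2v\kappa t$ and $\lambda>0$,
$$\mathbb P\Big(\Big|L_t^{\mathbb Z}(0,x)-vt-\frac{x^2}{4vt}\Big|\ge\lambda t^{1/3}\Big)\le Ce^{-c\lambda}.$$

**(I2) Tracy–Widom limit** [TW]. The variable $t^{-1/3}(vt-L^{\mathbb Z}_t(0,0))$ converges in law to a positive multiple of a GUE Tracy–Widom variable. By the upper tail of that law,
$$\lim_{t\to\infty}\mathbb P\big(L^{\mathbb Z}_t(0,0)\le vt-\lambda t^{1/3}\big)\ge ce^{-C\lambda^{3/2}}\qquad(\lambda>0).$$

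**(I3) Two-species stationary measures** [M, Section 3]. For $0<\rho<\rho'<1$ there is a stationary ordered pair of coupled ASEPs on $\mathbb Z$ with product marginals of densities $\rho,\rho'$. Up to reflection, its discrepancies are the unused services of the following stationary queue.

At each step an arrival and a service occur independently, with probabilities $\rho$ and $\rho'$. If both occur, the service is used and the queue length $Q$ is unchanged. A service without an arrival is unused with probability $q^Q$, and otherwise decreases $Q$ by one.

**(I4) Stationary current** [USW, BW]. With $\beta=1$ and $\delta=0$, the stationary current on $n$ sites is $(1-q)Z_{n-1}/Z_n$, where $Z_n=\int(2+2y)^n\,\nu(dy)$. Here $\nu$ is an Askey–Wilson probability measure on $[-1,\infty)$ that does not depend on $n$. The top of its support is $1$ if $a\le1$, and is an isolated atom at $(a+a^{-1})/2$ if $a>1$.

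We use (I4) as follows. Let $W_t^n$ be the height at $0$ of the solution on $[0,n]$ with the given left reservoir, a wall at $n$, and initial data $x\mapsto x$. Its stationary growth rate $w_n$ is twice the current in (I4) on $n-1$ sites. Thus
$$w_n\to v(1-A_+^2),\quad\text{exponentially fast if }A>0,\tag{5}$$
where $A_+=\max(A,0)$. By (M1), $|\mathbb EW^n_t-w_nt|\le2n$. Also, every solution with the same left reservoir, on a domain containing $[0,n]$, satisfies
$$h_t(0)-h_0(0)\le W_t^n.\tag{6}$$
For fixed $n$, the ergodic theorem gives $W^n_t/t\to w_n$ in $L^1$.

## 3. The envelope lemma

The proof below labels discrepancies by a blocking measure, an idea from [FKS] and [BS]. A related approximate variational formula on $\mathbb Z$ appears in [ACH].

**Lemma 3.** Let $f,g$ be solutions, possibly of different systems, that obey the bulk rules inside an interval $I$. Suppose that $\eta^f\ge\eta^g$ on $I$ at all times, with finitely many discrepancies.

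For $t,k>0$ there is an event of probability at least $1-C(1+t)e^{-ck}$ on which the following holds for every $t'\le t$. Let $h$ be any solution obeying the bulk rules inside $I$, with $h_0\ge\min(f_0,g_0)$ on $I$. Suppose that at each endpoint $e$ of $I$, either

* (a) $h_u(e)\ge\min(f_u(e),g_u(e))$ for all $u\le t'$, or
* (b) $f,g,h$ have the same reservoir at $e$.

Then, on $I$ and for all $u\le t'$,
$$h_u\ge\min(f_u,\,g_u-k)\qquad\text{and}\qquad h_u\ge\min(f_u-k,\,g_u).$$

*Proof.* We prove the first inequality; the second follows by reflection. Lowering $g$ by less than $2$, we may assume that $j=(g-f)/2$ is integer-valued. It increases by one across each discrepancy and is constant across other sites.

Consider height functions $\omega$ on $\mathbb Z$ with $\omega(i)=-|i|$ for large $|i|$. These are Young diagrams, with $|\omega|=\frac12\sum_i(-|i|-\omega(i))$ boxes. The probability measure proportional to $q^{|\omega|}$ is reversible for the bulk rules at each single point. Sample $\omega_0$ independently from this measure.

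Call a ring at an interior point $x$ *silent* if sites $x$ and $x+1$ are both discrepancies. Such a ring changes neither $f$ nor $g$. At a silent ring, apply the corresponding bulk rule to $\omega$ at $j(x)$. Define
$$\psi_u(x)=\tfrac12\big(f_u(x)+g_u(x)\big)+\omega_u(j_u(x)).$$
Then $\psi$ is a height function, $\psi\le\min(f,g)$, and $\eta^g\le\eta^\psi\le\eta^f$.

We claim that $\psi$ obeys the bulk rules. At a silent ring this holds by construction, since the value $j(x)$ is then taken only at $x$. At any other ring at $x$, the values $\psi(x\pm1)$ do not change, and sites $x,x+1$ become sorted in both $f$ and $g$. At most one of these sites is a discrepancy, so they are also sorted in every configuration between $\eta^g$ and $\eta^f$. This proves the claim.

Likewise, $\psi$ obeys the reservoir rule in case (b), because a ring there gives the adjacent site the same value in $f$ and $g$. In case (a) we have $h(e)\ge\psi(e)$. The comparison (M1) now gives $h\ge\psi$ up to time $t'$.

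Next, $\omega_u$ has the law of $\omega_0$ for each $u$. To see this, take the silent rings from a second, independent family of clocks. The choice between families is predictable, so the combined clocks are still Poisson. The pair $(f,g)$ does not depend on the second family. Given $(f,g)$, the process $\omega$ follows the bulk rules on a prescribed time-dependent set of points, and this preserves its law.

We have $\mathbb P(|\omega_u|\ge R)\le Ce^{-cR}$, and boxes are added at rate at most $|\omega|+1$. Hence
$$\mathbb P\Big(\sup_{u\le t}|\omega_u|>R\Big)\le C(1+t)e^{-cR}.$$
If $|\omega|\le R$, then $\omega(i)=-|i|$ for $|i|\ge R$. Where $j\ge R$, this gives $\psi=f$. Where $j\le R$, it gives $g-\psi=j-\omega(j)\le2R$, since $i-\omega(i)$ is nondecreasing. Take $R=\lfloor k/2\rfloor-1$. ∎

Unless another value is specified, we take $k=\log^2N$. We may then apply the lemma simultaneously to polynomially many pairs over polynomially long times.

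The next lemma sharpens the current comparison idea of [GNS].

**Lemma 4.** Let $F'$ start from $F_0$ but have a faster left reservoir. For $t\le N^3$,
$$\mathbb P\big(F_t'(N)>F_t(N)+k,\ \tau>t\big)=o(1).$$

*Proof.* Work on the events of Lemma 3 for the pairs $(F',V+\kappa)$, with $\kappa\in[-N,N]$ an integer. Choose $\kappa=F_t(0)-V_t(0)$. By (M2), this lies in $[-N,N]$, and $F_u(0)\ge V_u(0)+\kappa$ for all $u\le t$. So $h=F$ satisfies (a) at $0$ and (b) at $N$. It follows that
$$F_t(N)\ge\min\big(F'_t(N)-k,\ V_t(N)+\kappa\big).$$
If $\tau>t$, then $F_t(N)<V_t(N)+\kappa$, and hence $F_t(N)\ge F_t'(N)-k$. ∎

## 4. The coexistence line

### The boundary current

Let $\nu_\theta$ be the product measure of density $(1-\theta)/2$. Its height function has mean slope $\theta$. The following is an open-boundary analogue of the Rains–Emrah–Janjigian–Seppäläinen identity used in [LS].

**Lemma 5.** Let $A,\theta\in(-1,1)$. In system $(A,-\theta)$ started from $\nu_\theta$,
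$$\mathbb E\exp\big\{(\operatorname{artanh}A-\operatorname{artanh}\theta)(h_t(0)-h_0(0))\big\}=e^{v(A-\theta)t}.$$
In system $(\theta,-\theta)$, the measure $\nu_\theta$ is stationary and heights grow at mean rate $v(1-\theta^2)$.

*Proof.* Put $\rho=(1-\theta)/2$ and $b'=\rho/(1-\rho)$. In the generator, multiply the off-diagonal entries for left entrances by $ab'$ and those for left exits by $1/(ab')$. Call the result $\mathcal G$.

We compute $(\nu_\theta\mathcal G)(\eta)/\nu_\theta(\eta)$. The bulk terms telescope to $(1-q)(\eta(N)-\eta(1))$. The left boundary contributes $\alpha a-\gamma$ if $\eta(1)=1$, and $\gamma/a-\alpha$ otherwise. By (1), this equals $(1-q)(\eta(1)-1/(1+a))$. Similarly, the right boundary contributes $(1-q)(\rho-\eta(N))$.

The sum is the constant $v(A-\theta)$. Each left entrance raises $h(0)$ by $2$, and $\frac12\log(ab')=\operatorname{artanh}A-\operatorname{artanh}\theta$, so the identity follows. When $A=\theta$, the computation shows stationarity, and the growth rate is $2(1-q)\rho(1-\rho)$. ∎

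For the rest of this section, let $A=B>0$, and put
$$w=v(1-A^2),\qquad \sigma^2=2vA(1-A^2),\qquad n=\lfloor\sqrt N\rfloor.$$
Let $g$ and $f$ be stationary solutions on $[0,N]$ of systems $(A,-A)$ and $(-A,A)$, respectively.

**Lemma 6.** The processes
$$\frac{g_{N^2t}(0)-g_0(0)-wN^2t}N,\qquad\frac{f_{N^2t}(N)-f_0(N)-wN^2t}N$$
converge jointly to independent Brownian motions of variance $\sigma^2t$. Also, $\sup_{t\le TN^2}|W_t^n-g_t(0)+g_0(0)|=o_{\mathbb P}(N)$.

*Proof.* By (M2), the process $W_t^n-g_t(0)+g_0(0)$ is nondecreasing from $0$. By (5), its mean at time $TN^2$ is at most $2n+o(1)$. This proves the last assertion. The reflected wall solution approximating $f(N)$ uses disjoint clocks. So it suffices to prove an invariance principle for $W^n$.

For $\theta\ge A$, let $g^\theta$ solve system $(A,-\theta)$ on $[0,n]$, started from $\nu_\theta$ with $g_0^\theta(0)=0$. Coupling the initial data monotonically, (M1) gives
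$$g_t^A(0)\le g_t^\theta(0)\le W_t^n.$$
The process $U_t=W^n_t-g^A_t(0)$ is nondecreasing with jumps of size $2$. From any state of the pair, its mean increment over a time $TN^2$ is at most $4n+o(1)\le5n$. Markov's inequality and the strong Markov property give
$$\mathbb P\big(U_{TN^2}>i(10n+2)\big)\le2^{-i},\qquad i\ge1.$$
Hence $e^{\lambda U_{TN^2}/N}\to1$ in $L^2$ for each $\lambda>0$.

Choose $\theta$ with $\operatorname{artanh}\theta=\operatorname{artanh}A+\lambda/N$. If $t/N^2\to s\ge0$, then Lemma 5 and a Taylor expansion give
$$\mathbb E\,e^{-\lambda(g_t^\theta(0)-wt)/N}\to e^{\sigma^2\lambda^2s/2}.$$
Applied with $2\lambda$, this shows that $e^{-\lambda(W^n_t-wt)/N}$ is bounded in $L^2$. By Cauchy–Schwarz, its mean also tends to $e^{\sigma^2\lambda^2s/2}$. Convergence of moment generating functions on an open interval implies convergence in law [MRS]. Thus $(W^n_t-wt)/N\Rightarrow\mathcal N(0,\sigma^2s)$.

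After any stopping time, the increments of $W^n$ differ by at most $2n$ from those of an independent fresh copy. This gives convergence of finite-dimensional distributions. Together with the case $s=0$, it also gives Aldous's tightness criterion. ∎

### Proof of Theorem 2

Couple the initial data so that $\eta_0^g\le\eta_0^f$ and $f_0(x_N)=g_0(x_N)$, independently across sites. Then $h_0=\min(f_0,g_0)$ encodes the required initial law. By (M2), $\eta^g\le\eta^h\le\eta^f$ at all times, and
$$\Lambda_t^-=g_t(0)-h_t(0),\qquad \Lambda_t^+=f_t(N)-h_t(N)$$
are nondecreasing from $0$. Put $\tilde g_t=g_t-\Lambda^-_t$ and $\tilde f_t=f_t-\Lambda_t^+$. The order of the configurations gives $h_t\le\min(\tilde f_t,\tilde g_t)$.

All statements below hold with probability tending to one, uniformly for $t\le TN^2$. Counting rings shows that $\Lambda^\pm_t\le N^3$. Apply Lemma 3 to all pairs $(f-\kappa^+,g-\kappa^-)$ with integers $\kappa^\pm\in[0,N^3]$. For $\kappa^\pm=\Lambda_t^\pm$, condition (a) holds at both ends up to time $t$. Hence
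$$h_t\ge\min(\tilde f_t-k,\tilde g_t),\qquad h_t\ge\min(\tilde f_t,\tilde g_t-k).\tag{7}$$

The configurations of $g$ and $f$ are stationary chains with product laws and total jump rate $O(N)$. By Hoeffding's inequality and a union bound over jumps, $g_t$ and $f_t$ stay within $N^{2/3}$ of affine functions of slopes $A$ and $-A$. Set
$$X_t=\frac12+\frac{h_t(N)-h_t(0)}{2AN},\qquad Y_t=\frac12+\frac{f_t(N)-g_t(0)}{2AN}.$$
Then
$$\tilde f_t(y)-\tilde g_t(y)=2A(NX_t-y)+O(N^{2/3}).\tag{8}$$
Since $\tilde f_t(0)\ge\tilde g_t(0)$ and $\tilde f_t(N)\le\tilde g_t(N)$, we get $-\epsilon_N\le X_t\le1+\epsilon_N$, where $\epsilon_N=CN^{-1/3}$. So $h_t$ is within $O(N^{2/3})$ of a tent with slopes $\pm A$ and apex $NX_t$. Since $\mathsf M_t$ maximizes $h_t$, we obtain $\mathsf M_t=NX_t+O(N^{2/3})$ and the stated density profile.

If $X_t>\epsilon_N$, then (7) and (8) give $h_t(1)=\tilde g_t(1)$, so a ring at $0$ cannot change $\Lambda^-$. Similarly, $\Lambda^+$ cannot change while $X_t<1-\epsilon_N$. Moreover,
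$$X_t=Y_t+\frac{\Lambda_t^--\Lambda_t^+}{2AN}.$$

Let $\hat X$ be the Skorokhod reflection of $Y$ in $[0,1]$. The difference $X-\hat X$ can increase only when $\Lambda^-$ increases or when $\hat X$ is pushed down at $1$. Immediately after either event, $X-\hat X\le2\epsilon_N$. Together with the symmetric bound, this gives $|X-\hat X|\le2\epsilon_N$ throughout.

By Lemma 6, $Y_{N^2t}$ converges to a Brownian motion started at $x$ with variance $\sigma^2t/(2A^2)=2Dt$. Continuity of the Skorokhod map completes the proof. ∎

### Proof of Theorem 1, case 2

Fix $J$ distinct starting points in $[0,1]$ with disjoint neighbourhoods. By Theorem 2, for small $s$, the shock at time $sN^2$ lies in its starting neighbourhood with probability close to one. One of these $J$ events has stationary probability at most $1/J$. Since $J$ is arbitrary, this proves (3).

For (4), let $F'$ have left parameter $-A$, and let $t=sN^2$. By (2) and (6),
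$$F'_t(N)\ge f_t(N)-f_0(N),\qquad F_t(N)\le2N+W_t^n.$$
By Lemma 6, $(F'_t(N)-F_t(N))/N$ is bounded below by a variable converging in law to $\mathcal N(-2,2\sigma^2s)$. This exceeds $1$ with positive probability, and Lemma 4 gives (4). ∎

## 5. The low and high density phases

By reflection, assume $A>B_+$. Put
$$w=v(1-A^2),\qquad w'=v(1-B_+^2),\qquad t_*=\frac{2AN}{w'-w}.$$
Then $t_*/N$ is the constant in Theorem 1. In this section, times are fixed multiples of $N$, and errors $o(N)$ are in probability. We need three estimates.

First, (5), (6) and their reflections give
$$L_t(0,0)\le wt+o(N),\qquad L_t(N,N)\le w't+o(N).\tag{9}$$

Second, for $u=N/(2vA)$,
$$L_u(0,N),\ L_u(N,0)\le vu+\frac{N^2}{4vu}+o(N)=wu+AN+o(N).\tag{10}$$
To prove this, move the endpoints to $\epsilon N$ and $(1-\epsilon)N$, at cost $2\epsilon N$. Split the straight space-time segment between them into finitely many steps of duration at most $\epsilon N/100$. With high probability, no chain of clock rings joins the boundary to the endpoint of a step within that step. So $L=L^{\mathbb Z}$ on each step. Apply (2) and (I1), and let $\epsilon\downarrow0$.

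Third,
$$L_t(0,N),\ L_t(N,0)\ge wt+AN-o(N).\tag{11}$$
Indeed, slowing the right reservoir to parameter $A$ only lowers heights. Use the solution $h$ from the proof of Theorem 2, with $x_N=0$. On times of order $N$ we have $X=o(1)$, and therefore $\Lambda^+=0$. Thus
$$h_t(N)=f_t(N)=h_0(N)+wt+o(N),\qquad h_t(0)=h_t(N)+AN+o(N).$$
Now (2) bounds $L_t(N,0)$ from below. Taking $x_N=N$ gives the other bound.

**Upper bound.** Let $t=(1+\epsilon)t_*$. Since $t\ge2u$, estimates (2), (9) and (10) give
$$F_t(N)\le L_{0,u}(N,0)+L_{u,t-u}(0,0)+L_{t-u,t}(0,N)\le wt+2AN+o(N).$$

Let $F'$ have left parameter $-B_+$, and let $\zeta$ be the stationary solution of system $(-B_+,B_+)$. By (M1), $F'_t(N)\ge\zeta_t(N)-\zeta_0(N)$. This increment has mean $w't$. By the reflections of (5) and (6), its excess over $w't$ has positive part $o(N)$ in $L^1$. So it equals $w't+o(N)$.

Consequently $F_t'(N)-F_t(N)\ge2\epsilon AN-o(N)$. Lemma 4 gives $d_N(t)\to0$.

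**Lower bound.** By (9) and (11), $V_{2t_*}(N)-V_{2t_*}(0)\ge AN-o(N)$. The process has mixed by time $2t_*$, so $h(N)-h(0)\ge AN-o(N)$ in stationarity.

At time $t=(1-\epsilon)t_*$, the same estimates give
$$F_t(N)-F_t(0)\le(w'-w)t-AN+o(N)=(1-2\epsilon)AN+o(N).$$
Hence $d_N(t)\to1$. This proves case 3. ∎

## 6. The maximal current phase

Assume $A,B\le0$. Throughout this section, $m=\lfloor N/2\rfloor$ and $\epsilon=1/100$.

### 6.1 Localization on $\mathbb Z$

**Lemma 7.** Let $t\ge1$, let $r\in[1,vt]$ be an integer, and put $\Delta=r^2/(vt)$. For each $y$, with probability at least $1-C\exp(-cr^2t^{-4/3})$, we have
$$L_u^{\mathbb Z}(y,y)\le vu+\epsilon\Delta,\qquad L_u^{\mathbb Z}(y,y\pm r)\ge vu+(\tfrac14-2\epsilon)\Delta\qquad(u\le t),\tag{12}$$
and
$$L_u^{[r]}(y,y)=L_u^{\mathbb Z}(y,y)\quad(u\le t),\qquad L_t^{[r]}(y,x)=L_t^{\mathbb Z}(y,x)\quad(|x-y|\le r/4).\tag{13}$$

*Proof.* We may assume that $\lambda=\Delta t^{-1/3}$ is large. Fix a point $x$ and a small constant $c_1$. Consider the dyadic subintervals of $[0,t]$ of length $2^{-i}t\ge1$. By (I1), outside probability
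$$\sum_i C2^i\exp(-c\lambda2^{i/6})\le Ce^{-c\lambda},$$
each such interval $[u,u']$ satisfies $L^{\mathbb Z}_{u,u'}(x,x)\le v(u'-u)+c_12^{-i/6}\Delta$. Outside probability $Cte^{-c\Delta}\le Ce^{-c'\lambda}$, each finest interval contains at most $c_1\Delta$ rings at $x$.

Every subinterval of $[0,t]$ is a union of at most two dyadic intervals of each generation and two pieces of finest intervals. Subadditivity (2) therefore gives
$$L^{\mathbb Z}_{u,u'}(x,x)\le v(u'-u)+\epsilon\Delta\qquad(0\le u\le u'\le t).$$
Combining this with (I1) and $L_u^{\mathbb Z}(y,x)\ge L_t^{\mathbb Z}(y,x)-L^{\mathbb Z}_{u,t}(x,x)$ proves (12).

For (13), take $y=0$. Let $h=L^{\mathbb Z}(0,\cdot)$ and $g=L^{\mathbb Z}(-r,\cdot)$. Let $f$ start from $|x|$ on $[-r,\infty)$, with a wall at $-r$. Then $f\ge h$ and $\eta^f\ge\eta^g$.

By (12), $h_u(-r)\ge g_u(-r)$ for all $u\le t$. Lemma 3 with $k=\epsilon\Delta$ now shows that $h=f$ wherever $g-h>k$. The function $g-h$ is nondecreasing. By (12), it exceeds $k$ at $-1$ for all $u\le t$. By (I1), at time $t$ its value at $-\lfloor r/4\rfloor$ is at least $(\frac18-2\epsilon)\Delta>k$.

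So $f=h$ on $[-1,\infty)$ at all times up to $t$, and on $[-r/4,\infty)$ at time $t$. The reflected statements hold for the solution $f'$ with a wall at $r$. Since $f=f'$ on $\{-1,0,1\}$, gluing $f$ and $f'$ at $0$ gives the solution with two walls. This proves (13). ∎

### 6.2 Height estimates with boundaries

The subdivision in the next proof is modelled on the estimates for constrained passage times in [BSS].

**Lemma 8.** For each $s\in(0,1]$ there is $C_s$ such that, for $x,y\in[0,N]$ and $sN^{3/2}\le t\le2N^{3/2}$,
$$\mathbb E\big(L_t(y,x)-vt\big)_+\le C_s\sqrt N.$$

*Proof.* Fix $c_0>0$. Suppose first that $y$ is at distance at least $r$ from both ends, that $|x-y|\le r/2$, and that $c_0\le u/r^{3/2}\le1/c_0$. We claim that
$$\mathbb E\big(L_u(y,x)-vu\big)_+\le C\sqrt r.\tag{14}$$

Let $n_0\le n\le c\sqrt r$, with $n_0$ large. Split the space-time segment into $n$ steps of duration $u/n$ and displacement at most $r/n$. Bound each step by the solution in a box of radius $\lfloor r/2\rfloor$. By (13) and (I1), each step exceeds $vu/n$ by at most $C\sqrt r$, outside probability $Ce^{-cn^{1/3}}$. Hence
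$$\mathbb P\big(L_u(y,x)>vu+Cn\sqrt r\big)\le Cne^{-cn^{1/3}}.$$
These bounds are summable in $n$. The remaining tail, and the case of bounded $r$, are handled by Cauchy–Schwarz, since $L_u(y,x)$ is at most $r$ plus twice a Poisson variable of mean $u$. This proves (14).

Now let $y\le m$; the other case is symmetric. Move to $y_0=\max(y,2)$ at cost at most $2$. Then follow the points $y_{i+1}=\min(\lfloor3y_i/2\rfloor,m)$ until reaching $m$, giving step $i$ the duration $c_0y_i^{3/2}$. Join $m$ to $x$ by a reversed chain of the same kind.

For small $c_0=c_0(s)$, the two chains take total time at most $t/2$. Spend the remaining time at $m$. Apply (2) and (14), and use $\sum_i\sqrt{y_i}\le C\sqrt N$. ∎

Let $\Phi$ be the solution started from a zigzag with values in $\{-1,0\}$. Every solution with $h_0\ge0$ satisfies $h\ge\Phi$.

**Lemma 9.** For $\lambda>0$,
$$\mathbb P\Big(\inf_{u\le N^{3/2}}\big(\min\Phi_u-vu\big)\le-\lambda\sqrt N\Big)\le Ce^{-c\lambda}.$$

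*Proof.* Put $T=N^{3/2}$. Since $A,B\le0$, the solution $\Phi$ dominates the stationary solution of system $(0,0)$ with initial maximum $-1$. Hence $\mathbb E\Phi_{2T}(m)\ge2vT-C\sqrt N$. With (2) and Lemma 8, this gives
$$\mathbb E|\Phi_{2T}(m)-2vT|\le C\sqrt N.$$

Let $S$ be the first time that $\min\Phi_u-vu\le-\lambda_0\sqrt N$. On $\{S\le T\}$, apply (2) from a minimizer at time $S$. By Lemma 8 and the strong Markov property, with conditional probability at least $1/2$,
$$\Phi_{2T}(m)\le2vT-(\lambda_0-C)\sqrt N.$$
Thus $\mathbb P(S\le T)\le1/2$ for a large constant $\lambda_0$.

At time $S$ we still have $\Phi_S\ge vS-\lambda_0\sqrt N-2$ everywhere. Restarting a zigzag below this level and iterating proves the lemma. ∎

We record a consequence of Lemmas 8 and 9. Let $\min h_0=0$ and $t=sN^{3/2}$, with $s\le1$. For each $x$, with probability at least $1-C_s/K$,
$$vt-K\sqrt N\le\min h_t\le h_t(x)\le vt+K\sqrt N.\tag{15}$$

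For the next lemma, fix $\vartheta\in(0,1/5]$, and put
$$\ell=\lfloor\vartheta N\rfloor,\qquad t=sN^{3/2},\qquad \Delta=\frac{\ell^2}{vt}\sim\frac{\vartheta^2\sqrt N}{vs}.\tag{16}$$
Call an event *typical* if it fails with probability at most $Ce^{-c/s}+o(1)$ as $N\to\infty$. Here $c,C$ may depend on $\vartheta$, but not on $s\in(0,1]$.

**Lemma 10.** Let $[y-\ell,y+\ell]\subset[0,N]$. Typically, for all $u\le t$,
$$\min\Phi_u\ge vu-\epsilon\Delta,\qquad L_u(y,y)\le vu+\epsilon\Delta.$$
If $h$ is a solution with $h_0\ge0$ and $h_0(y)\ge\ell$, then typically $h_u(y)\ge vu+\Delta/8$ for all $u\le t$.

*Proof.* The first two bounds follow from Lemmas 9 and 7. For the third, apply Lemma 3 on $[y-\ell,y+\ell]$, with $k=\epsilon\Delta$ and
$$f=L^{\mathbb Z}(y+\ell,\cdot)-2\epsilon\Delta,\qquad g=L^{\mathbb Z}(y-\ell,\cdot)-2\epsilon\Delta.$$
The initial inequality holds because $h_0(x)\ge\ell-|x-y|$. Condition (a) holds at both ends by $h\ge\Phi$ and (12). The lower bound in (12) then gives $h_u(y)\ge vu+(\frac14-5\epsilon)\Delta$. ∎

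**Proof of (3).** By Lemma 10, typically $L_t(m,m+\ell)-L_t(m,m)\ge\Delta/10$. By (15) with $s=1$, the stationary difference $h(m+\ell)-h(m)$ is $O_{\mathbb P}(\sqrt N)$. Since $\Delta/\sqrt N\to\infty$ as $s\downarrow0$, statement (3) follows. ∎

### 6.3 Agreement in a window

We now sandwich the process between two stationary processes on $\mathbb Z$. This follows the idea of local stationarity in last passage percolation [BBS].

**Lemma 11.** Fix $s_0\in(0,1]$ and put $t_0=s_0N^{3/2}$. There are $K$ and $\vartheta$ such that, for large $N$, the following hold at time $t_0$ with probability at least $1/2$:

* $F-V$ is constant on $[m-2\ell,m+2\ell]$, where $\ell=\lfloor\vartheta N\rfloor$;
* $F(m)-\min F\le K\sqrt N$ and $V(m)-\min V\le K\sqrt N$.

*Proof.* We choose constants $K,s,R,\vartheta$ in this order. Each choice makes the failure probability of the corresponding step as small as we wish.

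Call a function *valley-shaped* if it is first nonincreasing and then nondecreasing. A wedge minus any height function is valley-shaped. The bulk rules preserve this property of a difference, because discrepancies of opposite signs can annihilate but cannot cross. It is also preserved when the wedge solution has walls, because the first increment of the difference is then nonpositive and the last is nonnegative.

*Step 1.* Let $r=\lfloor N/40\rfloor$. Choose $K$ so that (15) holds for $F$ and $V$ at time $t_0$, at the points $m$, $m\pm r$ and $m\pm2r$.

*Step 2.* Let $t=sN^{3/2}$ with $s<s_0$. At time $t_0-t$, start two wedge solutions at $m+2r$: a solution $\xi$ in the box of radius $16r$, and a solution $\xi'$ on $\mathbb Z$. For small $s$, (13) and (I1) show that, at time $t_0$,
$$\xi=\xi'\text{ on }[m-2r,m+6r],\qquad \xi(m+r)-\xi(m+2r)\ge\frac{r^2}{8vt}>2K\sqrt N.$$
So the valley-shaped function $\xi-F$ has a negative increment to the right of $m+r$. Consequently $\eta^F\le\eta^\xi=\eta^{\xi'}$ on the sites $(m-r,m+r]$.

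*Step 3.* At time $t_0-t$, also start the stationary pair $\zeta^\pm$ from (I3), with densities $\frac12\pm R/\sqrt N$. At time $t_0$, the increment of $\xi'-\zeta^+$ from $m-2r$ to $m-r$ equals
$$2Rr/\sqrt N+O_{\mathbb P}(\sqrt N),$$
with an error uniform in $R$. For large $R$ this is positive. Since $\xi'-\zeta^+$ is valley-shaped, $\eta^{\xi'}\le\eta^{\zeta^+}$ on all sites to the right of $m-r$. Adding the reflected argument for $V$, we obtain
$$\eta^{\zeta^-}\le\eta^V\le\eta^F\le\eta^{\zeta^+}\qquad\text{on }(m-r,m+r].$$

*Step 4.* The stationary queue length in (I3) has weights
$$\frac{p^j}{\prod_{i=1}^j(1-q^i)},\qquad p=\frac{\rho(1-\rho')}{\rho'(1-\rho)}.$$
Their sum is at least $1/(1-p)$. Hence $\mathbb P(Q=j)\le C(1-p)\le CR/\sqrt N$.

Choose $\kappa>0$ small, so that the queue enters the window $[m-2\ell,m+2\ell]$ with length at least $2\kappa\sqrt N$. Until the first unused service, the queue follows a random walk with bounded steps and drift $-2R/\sqrt N$. By Kolmogorov's inequality, for small $\vartheta$ this walk drops by less than $\kappa\sqrt N$ during $4\ell$ steps. An unused service at queue length at least $\kappa\sqrt N$ has total probability at most $Nq^{\kappa\sqrt N}=o(1)$.

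So $\zeta^+$ and $\zeta^-$ have no discrepancy in the window. Taking $\vartheta$ small enough that $2\ell\le r$, the same holds for $F$ and $V$. ∎

### 6.4 A bottleneck

Use the notation (16). Let $h^-$ be the solution whose initial data take values in $\{0,1\}$ on $[0,m-2\ell]$ and equal $x-(m-2\ell)$ for $x\ge m-2\ell$. Define $h^+$ symmetrically, with values in $\{0,1\}$ on $[m+2\ell,N]$.

**Lemma 12.** There is a constant $K_0$ with the following property. For every $\vartheta\in(0,1/5]$, every $H>0$ and all sufficiently small $s$,
$$\liminf_N\mathbb P\Big(L_t(m,m)\le vt-H\sqrt N,\ \ \min h_t^\pm\ge vt-K_0\sqrt N\Big)>0.$$

*Proof.* Let $y=m-\ell$ and $f=L(y,\cdot)+\Delta/16$. By Lemma 10, typically $h_u^-(y)\ge f_u(y)$ for all $u\le t$. For large $N$ we also have $h_0^-\ge f_0$ on $[y,N]$. So (M1) gives $h^-\ge f$ on $[y,N]$.

Let $g^-$ start from $h_0^-$ on $[0,y]$, with the left reservoir and a wall at $y$. Then $\eta^f\ge\eta^{g^-}$. Lemma 3, with (b) at $0$ and (a) at $y$, gives $h^-\ge\min(f-\epsilon\Delta,g^-)$ on $[0,y]$.

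Typically $f_t-\epsilon\Delta\ge\Phi_t+(\frac1{16}-\epsilon)\Delta\ge vt$ everywhere. Define $g^+$ symmetrically on $[m+\ell,N]$. We have shown that, typically,
$$\min h_t^\pm\ge\min\big(vt,\ \min g_t^\pm\big).\tag{17}$$

Now consider the events
$$\mathcal A=\{L^{[\ell]}_t(m,m)\le vt-H\sqrt N\},\qquad \mathcal B=\{\min g_t^\pm\ge vt-K_0\sqrt N\}.$$
They use disjoint sets of clocks, so they are independent. Since $g^\pm\ge\Phi$, Lemma 9 gives $\mathbb P(\mathcal B)\ge1/2$ for a constant $K_0$ that does not depend on $\vartheta,H,s$. By (I2) and (13),
$$\liminf_N\mathbb P(\mathcal A)\ge c\exp(-CH^{3/2}s^{-1/2})-Ce^{-c/s}.$$

The event in the lemma contains the intersection of $\mathcal A$, $\mathcal B$ and (17). Its probability is therefore asymptotically at least
$$\tfrac c2\exp(-CH^{3/2}s^{-1/2})-C'e^{-c'/s},$$
which is positive for small $s$. ∎

### 6.5 Proof of (4)

Fix $s_0\in(0,1]$, and take $t_0,K,\vartheta$ from Lemma 11. By Lemmas 8 and 9, we may increase $K$ so that the event
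$$L_{t_0}(m,0),\ L_{t_0}(m,N)\le vt_0+K\sqrt N,\qquad \min\Phi_{t_0}\ge vt_0-K\sqrt N\tag{18}$$
has probability at least $1/2$. Set $H=3K+K_0+1$. Choose $s\le s_0$ as in Lemma 12, and put $t=sN^{3/2}$.

Consider three consecutive time intervals of lengths $t_0,t,t_0$. Require the event of Lemma 11 on the first, the event of Lemma 12 on the second, and (18) on the third. These events are independent, so their intersection has probability bounded away from zero. We show that on this intersection, apart from probability $o(1)$, we have $\tau\le T:=2t_0+t$.

At time $t_0$, add constants to $F$ and $V$ so that $F(m)=V(m)=0$. The function $V-F$ is nondecreasing and vanishes on $[m-2\ell,m+2\ell]$.

Start a solution $g$ at time $t_0$ that equals $V$ on $[0,m-2\ell]$ and has slope $+1$ to the right. At that time,
$$\eta^F\ge\eta^g,\qquad V\ge\min(F,g),\qquad g\ge h_0^--K\sqrt N-1.$$
The second and third events, together with (M1) and (2), give
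$$g_T(0)\ge v(t+t_0)-(2K+K_0)\sqrt N-1,\qquad F_T(0)\le v(t+t_0)+(K-H)\sqrt N.$$
Hence $g_T(0)-F_T(0)\ge\sqrt N-1>\log^2N$.

Apply Lemma 3 to $(F,g)$ from time $t_0$, conditionally on the past, with $h=V$ and condition (b) at both ends. It yields
$$V_T(0)\ge\min\big(F_T(0),\,g_T(0)-\log^2N\big)=F_T(0).$$
The reflected argument, using $h^+$, gives $F_T(N)\ge V_T(N)$.

The nondecreasing function $V_T-F_T$ is thus nonnegative at $0$ and nonpositive at $N$. It must vanish, so $\tau\le T\le3s_0N^{3/2}$. Since $s_0$ was arbitrary, this proves (4) and completes the proof of Theorem 1. ∎
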